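# The algebraicity of $p$-adic higher Green's functions at real quadratic points

Claude

*Autonomous unpublished manuscript*

**Introduction.**

Gross and Zagier [13], and Gross, Kohnen and Zagier [12], predicted that the CM values of the higher Green's function of weight $k$ on a modular curve become logarithms of algebraic numbers once one applies a Hecke operator annihilating the cusp forms of weight $k$. This is now a theorem of Li [18] and of Bruinier, Li and Yang [4]. A real quadratic irrationality does not lie in the complex upper half plane, but it lies in Drinfeld's upper half plane $\mathcal H_p$ if $p$ is inert in its field. Darmon and Vonk [9] used this to define singular moduli for real quadratic fields, which correspond to weight $2$. Recently Hassan [14] defined $p$-adic Green's functions $G_k$ on such points for every even weight. On numerical grounds he conjectured that their values on principal divisors are linear combinations of logarithms of elements of ring class fields ([14], Conjecture 1.1).

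In this paper we prove Hassan's conjecture, for points in distinct fields, in the form which Gross and Zagier gave to theirs.

Fix a prime $p$ and an even weight $k=2r+2\ge4$, and let $\Gamma=SL_2(\mathbb Z[1/p])$. A real quadratic point $\tau\in\mathcal H_p$ determines a $\Gamma$-invariant modular symbol $J_\tau$. Its values are functions on $\mathcal H_p$, taken modulo polynomials, with logarithmic singularities along $\Gamma\tau$. Let
$$t=\sum_{p\nmid m}t_mT_m,\qquad t_m\in\mathbb Q,\tag{0.1}$$
be a Hecke operator annihilating the newforms of weight $k$ on $\Gamma_0(p)$. Then the polynomial ambiguity in $tJ_\tau$ can be removed in a unique way. The value of the resulting cohomology class at a second point $\sigma$ is $G_k(t\tau,\sigma)$.

**Theorem A.** *Let $\tau$ and $\sigma$ generate distinct real quadratic fields $K_1$ and $K_2$ in which $p$ is inert. Let $D_1$ and $D_2$ be the prime-to-$p$ parts of their discriminants, and let $H$ be the compositum of the narrow ring class fields of discriminants $D_1$ and $D_2$. Then, for $t$ as in (0.1),*
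$$G_k(t\tau,\sigma)=(D_1D_2)^{-r/2}\,\log_p\alpha\qquad\text{with }\alpha\in H^\times\otimes\mathbb Q .$$
*One can choose $\alpha$ to be a unit outside the rational primes which split in neither $K_1$ nor $K_2$.*

The orders need not be maximal, the discriminants need not be coprime, and $p=2$ is allowed. For $(p,k)=(2,4)$, $(2,6)$, $(2,12)$ and $(3,4)$ there are no newforms, so one may take $t=1$. Two parts of Hassan's conjecture remain open. We do not treat points in the same field, nor principal divisors which do not come from a Hecke relation.

Theorem A is deduced from a modularity statement. Counting the crossings of the geodesic of $\sigma$ with the Hecke translates of the geodesic of $\tau$, weighted by a Legendre polynomial, gives a cusp form $g_0$ of level one. Weighting them by a $p$-adic Legendre function of the second kind gives a series $g^{\rm an}$, from which $G_k$ is recovered as a limit. Let $E$ be the normalized Eisenstein series of weight $k_0=4(p-1)$.

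**Theorem B.** *Suppose that the discriminants of $\tau$ and $\sigma$ are prime to $p$. There are a constant $c_0$ and a series $g^{\rm alg}$, whose coefficients are $\overline{\mathbb Q}$-linear combinations of logarithms of elements of $H$, such that*
$$c_0+g^{\rm an}+g^{\rm alg}-k_0^{-1}\log_p(E)\,g_0$$
*is an overconvergent modular form of weight $k$ and tame level one.*

Two results are close to these. In weight $2$, Darmon and Vonk have announced the algebraicity of the norms to $\mathbb Q_p$ of their singular moduli (see the introduction of [14]). For CM points on Shimura curves, Bordignon and Hassan [3] prove a $p$-adic algebraicity theorem in higher weight, for sums over Galois orbits. We know of no earlier result for real quadratic points in weight $k>2$, even on average.

Our strategy is to deform a Hilbert modular form of weight one and restrict it to the diagonal. It is due to Darmon, Pozzi and Vonk [8], was used by Daas [6], and, as we understand it, underlies the announced work of Darmon and Vonk, with the same theta series as here. That such deformations of real dihedral forms involve logarithms of algebraic numbers was found by Darmon, Lauder and Rotger [7]; see Betina [2] for Hilbert forms. Rankin–Cohen brackets are used to reach higher weight, as in [12] and [18].

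Two further steps are needed. First, the Hida family through the theta series detects only the trace of $G_k$ to $\mathbb Q_p$, because the remaining direction is obstructed by global units. We remove the obstruction modulo $p^n$ by means of Taylor–Wiles primes [24], and then remove these primes again. Second, the newforms have slope $r>0$, so congruences between $q$-expansions do not suffice. We need a bound for overconvergence which is uniform in the weight and in the auxiliary level.

Section 1 defines $G_k$, and section 2 expresses it through $g^{\rm an}$. Section 3 decomposes the theta series and prepares the ramified places. The deformations are constructed in section 4, and their Fourier coefficients are computed in section 5. Section 6 contains the uniform bound. The theorems are proved in section 7.

**Contents**

1. The higher Green's function
2. Crossings of geodesics and a limit formula
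3. Theta series of weight one
4. Auxiliary primes and deformations
5. Fourier coefficients
6. A uniform bound for overconvergence
7. Overconvergence and algebraicity

**Notation**

- $\log$ is Iwasawa's logarithm, so that $\log p=0$.
- $\mathcal P$ is the space of polynomials of degree $\le 2r$.
- $\Gamma(N)\subset SL_2(\mathbb Z)$ is the principal congruence subgroup, and $\mathsf M_m$ is the set of integral matrices of determinant $m$.
- $T_m$ is the sum over $\mathsf M_m/\Gamma(1)$. Scalars always act trivially, so on modular forms $T_m$ is $m^{-r}$ times the usual operator.
- For $g=\sum a_mq^m$ we put $g[m]=m^{-r}a_m$ and $g[t]=\sum t_m\,g[m]$. We put $U=p^{-r}U_p$, so that $(Ug)[m]=g[pm]$.
- $L=K_1K_2$ and $F=\mathbb Q(\sqrt{D_1D_2})$. A prime denotes conjugation in a quadratic field and a bar denotes conjugation in $L/F$. The quadratic character of $L/F$ is $\chi$.
- $H$ is embedded once and for all in $\mathbb C$ and in $\mathbb C_p$. We have $pO_F=\mathfrak p_1\mathfrak p_2$, where $\mathfrak p_1$ is given by the embedding. Both primes are inert in $L$ and then split completely in $H$.

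## §1. The higher Green's function

We recall the construction of [14], which extends those of [9] and [20], in a form suited to our purpose. It is equivariant under $GL_2^+(\mathbb Z[1/p])$. So we may assume that the points of Theorem A are $p^e\tau$ and $\sigma$, where $e\in\{0,1\}$ and where $\tau,\sigma$ have discriminants $D_1,D_2$ prime to $p$. We keep this notation from now on.

Write $\vec z={}^t(z,1)$. Let $\gamma_\tau\in\Gamma(1)$ generate the stabilizer of $\tau$ modulo $\pm1$, with $\gamma_\tau\vec\tau=\varepsilon_1\vec\tau$ and $\varepsilon_1>1$. Define $\gamma_\sigma$ and $\varepsilon_2$ in the same way.

We view functions of $z$ as homogeneous functions of $\vec z$ of degree $2r$. The group $GL_2^+(\mathbb Q)$ acts by $(g\Psi)(\vec z)=\det(g)^r\Psi(g^{-1}\vec z)$. Let $\mathcal M$ be the module of functions which, on each affinoid of $\mathcal H_p$, are the sum of a rigid analytic function and finitely many terms $P_w(z)\log(z-w)$, with $P_w\in\mathcal P$ and $w\in K_1\cup\mathbb Q_p$. The derivative of order $k-1$ maps $\mathcal M/\mathcal P$ to the rigid meromorphic functions of weight $k$.

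For a real quadratic $w$, let $\mathcal C_w$ be the geodesic from $w'$ to $w$ in the complex upper half plane, and put $s_w(z)=(z-w)(z-w')/(w-w')$. Let $\mathcal D=\sum m_w[w]$ be a rational combination of finitely many $\Gamma(1)$-orbits in $K_1\setminus\mathbb Q$. For cusps $a,b$ define the finite sums
$$\deg_{\mathcal D}\{a,b\}=\sum m_w\,(\mathcal C_w\cdot\{a,b\})\,s_w^r,\qquad j_{\mathcal D}\{a,b\}=\sum m_w\,(\mathcal C_w\cdot\{a,b\})\,s_w^r\log(z-w)\in\mathcal M/\mathcal P.$$
An element $g$ carries $s_w^r\log(z-w)$ to $s_{gw}^r\log(z-gw)$, up to a polynomial and up to $s_{gw}^r$ times a function depending only on $g$. So on divisors with $\deg_{\mathcal D}=0$, the symbol $j_{\mathcal D}$ is $\Gamma(1)$-invariant and Hecke equivariant.

The eigenvalues of $T_p$ in level one and weight $k$ differ from $\pm(p+1)$. We may therefore fix an even polynomial $R\in\mathbb Q[X]$ with $R(p+1)=1$ such that $R(T_p)$ kills $H^1(\Gamma(1),\mathcal P)$ and all $\Gamma(1)$-invariant modular symbols with values in $\mathcal P$. The divisor $\mathcal D=R(T_p)[\Gamma(1)\tau]$ then has $\deg_{\mathcal D}=0$.

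**Lemma 1.1.** *The limit $J=\lim_nT_{p^{2n+e}}\,j_{\mathcal D}$ exists in $\mathcal M/\mathcal P$, uniformly on affinoids, and is $\Gamma$-invariant. The singularities of $J\{a,b\}$ are the terms $(\mathcal C_w\cdot\{a,b\})s_w^r\log(z-w)$ with $w\in\Gamma p^e\tau$.*

*Proof.* The operator $T_{p^j}$ is the sum over the vertices of the Bruhat–Tits tree at distance $j,j-2,\dots$ from the standard vertex. A vertex at distance $j$ is represented by $g_0\,{\rm diag}(p^j,1)$ with $g_0\in\Gamma(1)$.

The points of $\mathcal D$ reduce to a finite subtree, and $\deg_{\mathcal D}=0$. Hence for large $|z|$ each value of $j_{\mathcal D}$ is a polynomial plus $\sum_{i\ge1}b_iz^{-i}$, where $|b_i|\le C^i$ with $C$ independent of the cusps. The matrix ${\rm diag}(p^j,1)$ turns this series into $p^{jr}\sum b_ip^{ji}z^{-i}$, which is $O(p^{j(r+1)})$ on a given affinoid.

So the sum over all vertices of parity $e$ converges, and it is $\Gamma$-invariant. Summation over these vertices turns $T_p^2$ into $(p+1)^2$. As $R(p+1)=1$, the singularities are as stated. $\square$

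The Mayer–Vietoris sequence of the tree shows that $H^1(\Gamma,\mathcal P)=0$. It also identifies $H^2(\Gamma,\mathcal P)$ with the quotient of $H^1(\Gamma_0(p),\mathcal P)$ by its old part, and $t$ kills this quotient. Hence the cocycle $\gamma\mapsto tJ\{\infty,\gamma\infty\}$ lifts to a unique class $\mathcal J\in H^1(\Gamma,\mathcal M)$.

**Definition 1.2.** Let ${\rm ev}_\sigma(\Psi)$ be $(\sigma-\sigma')^{-r}$ times the coefficient of $u^r$ in $\Psi(\vec\sigma+u\vec\sigma')$. This linear form on $\mathcal M$ is $\gamma_\sigma$-invariant. We put
$$G=G_k(t\,p^e\tau,\sigma)=\mathcal J[\sigma]:={\rm ev}_\sigma(\mathcal J(\gamma_\sigma)).$$
Up to the factor $(-1)^rr!$, the form ${\rm ev}_\sigma$ is the iterated raising operator used in [14].

**Remark 1.3.** The symbol $tJ$ does not depend on how $J$ is normalized. Two invariant symbols of weight $k$ with the same principal parts differ by a rigid analytic symbol $J'$. Its annular residues form a new modular symbol of level $p$, so $tJ'$ has no residues. By the Mittag-Leffler decomposition, a primitive of $tJ'$ is, modulo $\mathcal P$, the sum of its parts along the edges at distance $j$. These parts are translates of a bounded family, by Manin's continued fraction argument. The estimate of Lemma 1.1 now gives $tJ'=0$.

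## §2. Crossings of geodesics and a limit formula

Let $V=M_2(\mathbb Q)$, and let $V_+$ be its subset of matrices of positive determinant. Put
$$x_{++}=\det(x\vec\tau,\vec\sigma),\quad x_{+-}=\det(x\vec\tau,\vec\sigma'),\quad x_{-+}=\det(x\vec\tau',\vec\sigma),\quad x_{--}=\det(x\vec\tau',\vec\sigma').$$
The map $x\mapsto x_{++}$ identifies $V$ with $L$, and $x_{--}=\bar x_{++}$. With $\delta=(\tau-\tau')(\sigma-\sigma')\in F$, put $\nu(x)=x_{++}x_{--}/\delta$. Then
$$\nu(x)'=-x_{+-}x_{-+}/\delta,\qquad \nu(x)+\nu(x)'=\det x.$$
The ratio $-\nu/\nu'$ is a cross ratio of the four end points. So for $x\in V_+$, the geodesics $x\mathcal C_\tau$ and $\mathcal C_\sigma$ cross exactly when $\nu(x)\gg0$. At $p$, the element $\delta$ is a unit and $M_2(\mathbb Z_p)$ is identified with $O_{L,p}$.

The torus $L^1$ of elements of norm one in $L/F$ acts on $V$. We have
$$z/\bar z=N_{L/K_1}(z)\,N_{L/K_2}(z)/N_{L/\mathbb Q}(z).\tag{2.1}$$
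Hence every $\gamma\in L^1$ acts as $x\mapsto g_2xg_1^{-1}$, where $g_1$ fixes $\tau$, $g_2$ fixes $\sigma$, and $\det g_1=\det g_2$. The sign ${\rm sgn}(\gamma)$ of this determinant is the product of the signs of $\gamma$ at the two real places of $F$. The action of $\gamma$ multiplies $(x\mathcal C_\tau\cdot\mathcal C_\sigma)$ by ${\rm sgn}(\gamma)$.

The Rankin–Cohen polynomials are
$$B_{k_1,k_2}(\nu)=\sum_{i=0}^r\binom{r+k_1-1}{r-i}\binom{r+k_2-1}{i}\nu^i(-\nu')^{r-i}.$$
Put $P=B_{1,1}$, and let $P^\flat$ be the derivative of $B$ with respect to $k_1$ at $(1,1)$. We write $P(x)$ for $P(\nu(x))$. Note that $P(\nu)\in(D_1D_2)^{r/2}\mathbb Q$.

Let $f$ be a function on $V_+$ supported in a lattice. If $f$ is left invariant under $\gamma_\sigma$, respectively right invariant under $\gamma_\tau$, put
$$\Sigma_1(f;a,b)=\!\!\sum_{x\in\langle\gamma_\sigma\rangle\backslash V_+}\!\!(x\{a,b\}\cdot\mathcal C_\sigma)f(x)q^{\det x},\qquad \Sigma_2(f;a,b)=\!\!\sum_{x\in V_+/\langle\gamma_\tau\rangle}\!\!(x\mathcal C_\tau\cdot\{a,b\})f(x)q^{\det x}.$$
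We abbreviate $\Sigma_1(f)=\Sigma_1(f;\infty,\gamma_\tau\infty)$ and $\Sigma_2(f)=\Sigma_2(f;\infty,\gamma_\sigma\infty)$. If $f$ has both invariances, unfolding shows that both series equal
$$\Sigma(f)=\sum_{x\in\langle\gamma_\sigma\rangle\backslash V_+/\langle\gamma_\tau\rangle}(x\mathcal C_\tau\cdot\mathcal C_\sigma)f(x)q^{\det x}.$$

Split $\log x_{++}=l_1+l_2$, where $l_1=\frac12\log(x_{++}/x_{-+})$ is invariant under $\gamma_\sigma$ and $l_2=\frac12\log(x_{++}x_{-+})$ is invariant under $\gamma_\tau$. Let $\phi_0$ be the characteristic function of $M_2(\hat{\mathbb Z})$. The series of Theorem B are
$$g_0=\Sigma(\phi_0P),\qquad g^{\rm an}=\Sigma_1(\phi_0Pl_1)+\Sigma_2(\phi_0Pl_2)+\Sigma(\phi_0P^\flat).\tag{2.2}$$

**Lemma 2.1.** *Let $\phi$ be a Schwartz function on $V(\mathbb A_f)$ which agrees with $\phi_0$ outside $N$ and has the invariance needed for $\Sigma_i$. Then $\Sigma_i(\phi P;a,b)$ is the non-constant part of a modular form of weight $k$ on some $\Gamma(N^j)$.*

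*Proof.* The adjugate interchanges the two cases, so let $i=1$. Let $\mathbb H$ be the direct limit of the first cohomology groups of the modular curves with coefficients in $\mathcal P$. Since $k>2$, it is a direct sum of irreducible generic representations $\pi$ of $GL_2(\mathbb A_f)$, each of which occurs in the holomorphic forms of weight $k$.

At a level $N^j$ for which $\phi$ is bi-invariant, the locally finite cycle $\{a,b\}\otimes s_\tau^r$ defines a vector $\zeta\in\mathbb H$. The closed geodesic $\mathcal C_\sigma\otimes{\rm ev}_\sigma$ defines a smooth linear form $\zeta^*$. Both are spherical outside $N$. We have $P(x)=\det(x)^r{\rm ev}_\sigma(s_{x\tau}^r)$, by the expansion which gives (2.3) below. By strong approximation, the $m$-th coefficient of our series is therefore a constant times
$$m^r\int_{\det g=m}\phi(g)\langle g\zeta,\zeta^*\rangle\,dg .$$
This is a finite sum of products $m^{k/2}\prod_\ell W_\ell(m)$, where
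$$W_\ell(y)=|y|\int_{\det g=y}\phi_\ell(g)\langle\pi_\ell(g)\zeta_\ell,\zeta_\ell^*\rangle\,dg .$$
The Mellin transforms of $W_\ell$ are Godement–Jacquet integrals. By [10], the transform against $\xi|\cdot|^{s-1/2}$ lies in $L(s,\pi_\ell\otimes\xi)\,\mathbb C[\ell^{\pm s}]$ for every character $\xi$. This property characterizes the Kirillov model ([16], §2). For $\ell\nmid N$ the function $W_\ell$ is spherical. So each product gives the non-constant Fourier coefficients of a form in $\pi$, of level a power of $N$. $\square$

**Lemma 2.2.** *For $\gamma\in L^1$ and $i=1,2$, the difference $\Sigma_i(\gamma\phi_0\cdot Pl_i)-{\rm sgn}(\gamma)\Sigma_i(\phi_0Pl_i)$ is the non-constant part of a modular form of weight $k$ and level one.*

*Proof.* Let $i=1$ and substitute $g_2xg_1^{-1}$ for $x$. This produces the factor ${\rm sgn}(\gamma)$ and changes $l_1$ by a constant. It also replaces $\{\infty,\gamma_\tau\infty\}$ by
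$$\{s,\gamma_\tau s\}=\{\infty,\gamma_\tau\infty\}+\gamma_\tau\{\infty,s\}-\{\infty,s\},\qquad s=g_1^{-1}\infty .$$
Since $l_1(x\gamma_\tau)=l_1(x)+\log\varepsilon_1$, the difference is a linear combination of $\Sigma_1(\phi_0P;s,\gamma_\tau s)$ and $\Sigma_1(\phi_0P;\infty,s)$. Now apply Lemma 2.1. The case $i=2$ is the same. $\square$

**Proposition 2.3.** *There is a polynomial $R_0\in\mathbb Q[X]$ with $R_0(1)=1$ such that*
$$2G=\lim_{n\to\infty}\big(R_0(U^2)\,U^{2n+e}g^{\rm an}\big)[t].$$

*Proof.* For $x\in V_+$ put $\Psi_x(\vec z)=s_{x\tau}(\vec z)^r\log\det(x\vec\tau,\vec z)$. These functions are homogeneous only up to a logarithmic term. They lie in an extension $\widetilde{\mathcal M}$ of $\mathcal P$ by $\mathcal M$, and $g\Psi_x=\Psi_{gx}$ if $\det g$ is a power of $p$.

Expand $(x_{++}+ux_{+-})^{r+s}(x_{-+}+ux_{--})^r$ in $u$. The coefficient of $u^r$ is $x_{++}^s\delta^rB_{1+s,1}(\nu(x))$. Differentiating at $s=0$ gives
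$${\rm ev}_\sigma\Psi_x=\det(x)^{-r}\big(P(x)\log x_{++}+P^\flat(x)\big).\tag{2.3}$$

For a generic point $z_0$ of the complex upper half plane, define a cocycle on $\Gamma(1)$ by
$$\mathcal K_m(\gamma)=\tfrac12\sum_{x\in\mathsf M_m}\big(x\{\infty,\gamma_\tau\infty\}\cdot\{z_0,\gamma z_0\}\big)\Psi_x .$$
Its class is independent of $z_0$, and $T_p\mathcal K_m=\mathcal K_{pm}+p\mathcal K_{m/p}$ in cohomology. Take ${\rm Im}\,z_0$ large in terms of $m$. Then the closed geodesics $x\mathcal C_\tau$ meet $\{z_0,\gamma z_0\}$ just as they meet $\{\infty,\gamma\infty\}$. Insert (2.3), and unfold the $l_1$-term along $\gamma_\sigma$ and the other terms along $\gamma_\tau$. This gives
$$2\,{\rm ev}_\sigma\mathcal K_m(\gamma_\sigma)=g^{\rm an}[m].\tag{2.4}$$

Define $\mathcal K_\Theta$ for a Hecke operator $\Theta$ by linearity in the $T_m$, and let $\Theta_n=t\,R(T_p)T_{p^{2n+e}}$. Modulo $\mathcal P$, the function $\Psi_x$ depends only on $x\tau$. Hence $\mathcal K_{\Theta_n}$ has values in $\mathcal M$ and lifts the cocycle of $tT_{p^{2n+e}}j_{\mathcal D}$. By Lemma 1.1, the difference $\mathcal J-\mathcal K_{\Theta_n}$ tends to $0$ modulo $\mathcal P$.

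Since $PSL_2(\mathbb Z)=\mathbb Z/2*\mathbb Z/3$, a cocycle is a pair of elements killed by the two norms. So we can change the difference by a $\mathcal P$-valued cocycle to make it tend to $0$. Now apply $R(T_p)$. It kills $H^1(\Gamma(1),\mathcal P)$. It fixes the restriction of $\mathcal J$, because $T_p^2$ acts by $(p+1)^2$ on classes restricted from $\Gamma$. Finally, $H^1(\Gamma(1),\mathcal M)$ injects into $H^1(\Gamma(1),\widetilde{\mathcal M})$, as $\mathcal P^{\Gamma(1)}=0$. We obtain
$$G=\lim_n\mathcal K_{R(T_p)\Theta_n}[\sigma].$$
By (2.4), the proposition holds with $R_0(X^2)=X^{2\deg R}R(X+pX^{-1})^2$. $\square$

## §3. Theta series of weight one

For a generic representation $\pi_v$ of $GL_2(F_v)$, let $\mathcal W(\pi_v)$ be its Kirillov model for the standard additive character, multiplied by $|\cdot|^{-1/2}$. Let $\pi$ be holomorphic and cuspidal of odd weight $(k_1,k_2)$, with central character of finite order. For $W\in\otimes_v\mathcal W(\pi_v)$, the series
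$$\sum_{\nu\gg0}\nu^{(k_1-1)/2}\nu'^{(k_2-1)/2}\,W(\nu)\,q^\nu\tag{3.1}$$
is a Hilbert cusp form. It is invariant under the elements of $SL_2(F)$ which fix $W$. The *bracket* of a form $f=\sum a(\nu)q^\nu$ of weight $(k_1,k_2)$ is
$$[f]=\sum B_{k_1,k_2}(\nu)\,a(\nu)\,q^{{\rm tr}\,\nu}.$$
It has weight $k_1+k_2+2r$, and $f\mapsto[f]$ is equivariant for the diagonal $SL_2$.

Let $\mathsf K\subset L^1(\mathbb A_f)$ be the stabilizer of $\phi_0$. It contains $L^1_p$. By (2.1), the map $z\mapsto z/\bar z$ makes
$$L^1(\mathbb A)/L^1\,L^1(\mathbb R)^0\,\mathsf K$$
a quotient of ${\rm Gal}(H/L)$. Consider the characters of this group which are non-trivial at both real places of $F$. Extend each of them to a Hecke character $\psi$ of $L$ of finite order, by Tate's lifting theorem. After a twist provided by the Grunwald–Wang theorem, we may assume that $\psi_p=1$.

The character $\psi/\bar\psi$ of ${\rm Gal}(H/L)$ is totally odd. So $\rho={\rm Ind}_L^F\psi$ is irreducible and totally odd, and it corresponds to a cuspidal representation $\pi$ of weight $(1,1)$. Put $\omega=\det\rho$. By [16], §§1 and 4, the map which sends $\phi_v$ to
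$$W_v(\phi_v)(y)=\int_{\nu(x)=y}\phi_v(x)\,\psi_v(x_{++})\,dx$$
is an $SL_2(F_v)$-equivariant map from the Weil representation to $\mathcal W(\pi_v)$.

Fourier inversion and the Hasse norm theorem give rational constants $c_\psi$ such that, for $\nu\gg0$ and every $\mathsf K$-invariant $\phi$,
$$\sum_{\nu(x)=\nu}(x\mathcal C_\tau\cdot\mathcal C_\sigma)\,\phi(x)=\sum_\psi c_\psi\int_{\nu(x)=\nu}\phi(x)\,\psi(x_{++})\,dx .\tag{3.2}$$
On the left $x$ runs over $\langle\gamma_\sigma\rangle\backslash V/\langle\gamma_\tau\rangle$, and on the right over $V(\mathbb A_f)$. Write $\theta(\nu)$ for the value of (3.2) at $\phi_0$. The form $\sum\theta(\nu)q^\nu$ is invariant under $SL_2(\mathbb Z)$, and its bracket is $g_0$. So $g_0$ is a cusp form of level one.

Fix a non-empty finite set $S$ of primes, with $p\notin S$. We choose it so that outside $S$ the field $H$ and all $\psi$ are unramified, $\delta$ is a unit, and $M_2(\mathbb Z_\ell)$ is identified with $O_{L,\ell}$.

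For $v\mid S$, the representation $\pi_v$ is supercuspidal or is a principal series $\pi(\xi_1,\xi_2)$. In the first case its only *neighbour* is $\pi_v$. In the second case its neighbours are the irreducible representations $\pi(\xi_1X^{\rm ord},\xi_2X^{-{\rm ord}})$. By a *trace* we mean the trace of a fixed element of the Weil group on the parameter of a neighbour, viewed as a function of the neighbour.

**Lemma 3.1.** *There is an idempotent $\mathbf e_S$ in the Hecke algebra of $GL_2(F_S)$, with central character $\omega_S$, which is non-zero on a generic irreducible representation exactly when this is a neighbour of $\pi_S$. There is also a family of $SL_2(\mathbb Z_S)$-fixed vectors $\mathbf W_S\in\mathcal W(\pi'_S)$, for $\pi_S'$ running over the neighbours, with the following properties.*

(i) *At $\pi_S$ it equals $W_S(\phi_0)$.*

(ii) *Each $\mathbf W_S(y)$ is a linear combination of products of traces, with at most one factor for each $v$. The coefficients lie in a number field and have denominators at $p$ bounded independently of $y$.*

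(iii) *If $v$ does not split in $L$, then twisting $\pi'_v$ by $\chi_v$ multiplies $\mathbf W_S(y)$ by $\chi_v(\delta y)$.*

*Proof.* In the supercuspidal case, let $\mathbf e_v$ be a normalized matrix coefficient. Otherwise, let it be the idempotent of the character $\xi_1(a)\xi_2(d)$ of $\Gamma_0(v^c)$, where $c$ is the conductor of $\xi_1/\xi_2$. In both cases $\mathbf e_v\pi'_v$ is a line for a neighbour $\pi'_v$, and is zero for other generic representations. Let $W^0_v$ be the normalized generator of this line.

Any fixed translate of $W_v^0$ satisfies (ii). In the supercuspidal case it takes finitely many values. For principal series, up to a monomial in $X$, it has the form
$$y\mapsto\int_{x_1x_2=y}\phi(x_1,x_2)\,\xi_1(x_1)\xi_2(x_2)X^{{\rm ord}(x_1/x_2)}$$
with $\phi$ independent of $X$. So its values are Laurent polynomials with bounded coefficients. If $c=0$, they are symmetric in the two Satake parameters, hence are combinations of $1$ and the traces of the powers of Frobenius. If $c>0$, each $X^j$ is a combination, with bounded coefficients, of the traces of two lifts of the $j$-th power of Frobenius.

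The vector $W_S(\phi_0)$ is fixed by $SL_2(\mathbb Z_S)$, because $M_2(\mathbb Z)$ is self-dual. Since $\pi_S$ is irreducible, $W_S(\phi_0)$ is a finite combination of translates of $\otimes W^0_v$. Form the same combination for all neighbours and average it over $SL_2(\mathbb Z_S)$. This gives (i) and (ii).

For non-split $v$, twisting by $\chi_v$ followed by multiplication by $\chi_v(\delta y)$ is an involution on such families. It preserves the invariance under $SL_2(\mathbb Z_S)$ and property (ii). It preserves (i), since $W_S(\phi_0)$ is supported on the values of $\nu$. Averaging over these involutions gives (iii). $\square$

For $v\nmid pS$, let $\mathbf W_v$ be the spherical function, a polynomial in the Hecke eigenvalue $T_v$. For inert $v$ it also satisfies (iii).

## §4. Auxiliary primes and deformations

What follows depends on a large integer $n$. The letter $C$ denotes constants which are independent of $n$, of the set $Q$ below, and of the arguments of the functions considered. *Bounded* means having values in $p^{-C}\overline{\mathbb Z}_p$, and $x\approx y$ means $x-y\in p^{n-C}\overline{\mathbb Z}_p$. An *approximate* homomorphism or derivation is a bounded map which becomes a continuous homomorphism or derivation modulo $p^{n-C}$.

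**Lemma 4.1.** *For each $n$ there is a set $Q$ of primes, of size independent of $n$ and disjoint from any given finite set, with the following properties.*

(i) *Each $\ell\in Q$ is congruent to $1$ modulo $p^n$ and splits completely in $L$. Its Frobenius in $H$ is complex conjugation.*

(ii) *There is an approximate homomorphism $\eta$ on $L^1(\mathbb A_f)/L^1$ which is $\approx-\frac12\log$ on $L^1_{\mathfrak p_1}$. It is $\approx0$ on $L^1_{\mathfrak p_2}$, on $L^1_S$, and on the maximal compact subgroups outside $p$ and $Q$.*

*Proof.* Let $\Omega$ be the group of $S$-units in $L^1$, and let $L_\infty=L(\mu_{p^\infty})$. The Kummer map $G_{L_\infty}\to{\rm Hom}(\Omega,\mathbb Z_p(1))$ has open image. Since $H$ is unramified at $p$, we have $H\cap L_\infty=L$. So the elements of $G_{L_\infty}$ which induce complex conjugation on $H$ form a non-empty open set. Choose elements $g_j$ of this set whose images form a basis of ${\rm Hom}(\Omega,\mathbb Q_p(1))$.

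Choose primes $\mathfrak L_j$ of $L$ of degree one with Frobenius $g_j$ in $H(\mu_{p^n},\Omega^{1/p^n})$. Let $Q$ be the set of primes below them. The $p^n$-th power residue symbol at $\mathfrak L_j$ agrees on $\Omega$ with $g_j$ modulo $p^n$. Hence a combination of these symbols, with coefficients independent of $n$, is $\approx\frac12\log$ on $\Omega$.

This defines $\eta$ on the subgroup generated by $L^1$, by $L^1_S$ and by the maximal compact subgroups. That subgroup has finite index, independent of $n$, so $\eta$ extends. $\square$

Put $\tilde\eta(z)=\eta(z/\bar z)$. This is an approximate idele class character of $L$.

**Hida families.** We move algebraic coefficients to $\mathbb C_p$ by an embedding $\iota$ of $\overline{\mathbb Q}$, which need not be related to the fixed embedding of $H$. The weight $k_i$ always belongs to $\mathfrak p_i$. Let $\mathcal O$ be the ring of integers of a large finite extension of $\mathbb Q_p$, independent of $n$. Let $\Delta_Q$ be the $p$-part of $\prod_{v\mid Q}(O_F/v)^\times$. Put
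$$\Lambda=\mathcal O[[1+2pO_{F,p}]],\qquad A=\Lambda[\Delta_Q],$$
and let $\mathfrak a\subset A$ be the augmentation ideal.

Fix $\psi$. A *classical point* $\lambda$ consists of the following data.

- A holomorphic cuspidal representation $\pi'$ of weight $(k_1,k_2)$, with $k_i>1$ and $k_i\equiv1\bmod k_0$. It has central character $\omega$, is unramified outside $pSQ$, and $\pi'_S$ is a neighbour of $\pi_S$.
- For each $v\mid pQ$, a character $\xi_v$ with $\xi_v1_{O_v}\in\mathcal W(\pi'_v)$.

For $v\mid Q$ we require $\xi_v$ to factor through $\Delta_Q$ on units, and we put $\beta_v=\xi_v$. For $v=\mathfrak p_i$ we require $\xi_v$ to be unramified and $\beta_v(y)=\xi_v(y)y^{(k_i-1)/2}$ to take unit values. Let $\mathbb T_Q\subset\prod_\lambda\overline{\mathbb Z}_p$ be the $A$-algebra generated by the $T_v$, for $v\nmid pSQ$, and the $\beta_v(y)$. Here $A$ acts through the restrictions of the $\beta_v$ to units. We use three known facts.

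**(H1)** (Hida [15]; see also [22] and, for $p=2$, [1].) There is a finite free $A$-module $\mathbb M_Q$ with commuting actions of the $T_v$, the $\beta_v(y)$ and $p^C\mathbf e_S$. The systems of eigenvalues on $\mathbf e_S\mathbb M_Q$ in weight $(k_1,k_2)$ are the classical points of that weight. The duals of $(\mathbb M_Q/\mathfrak a)[1/p]$ and $(\mathbb M_\emptyset/\mathfrak a)[1/p]$ are the Iwahori-fixed and the spherical vectors of one smooth representation $\Pi$ of $GL_2(F_Q)$.

Here $\mathbb M_Q$ is the dual of the space of nearly ordinary forms on the definite quaternion algebra over $F$ which is split at all finite places, with a sufficiently small level at $S$. We include in $\mathbf e_S$ the projector onto the invariants of the torsion subgroup of $O_{F,p}^\times$.

**(H2)** ([15], [23], [25].) Each $\lambda$ has a Galois representation $\rho_\lambda$ of determinant $\omega$. Its traces at $v\nmid p$ are given by the local Langlands correspondence. For $v\mid Q$, its restriction to $G_v$ has constituents $\beta_v$ and $\omega/\beta_v$. For $v\mid p$, it has a line on which $G_v$ acts through $\beta_v$. We use geometric Frobenius elements.

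For $v\mid pQ$, the representation $\rho|G_v$ is the sum of two unramified characters with opposite values at Frobenius. A *stabilization* is a choice of one of them, $\xi_v$, for each such $v$. It defines a system of eigenvalues $\lambda_0$ of weight one.

**(H3)** For $Q=\emptyset$, the system $\lambda_0$ occurs in $\mathbf e_S\mathbb M_\emptyset/\mathfrak a$. This is Wiles's argument ([25], §1.4): multiply the stabilized eigenform in $\mathbf e_S\pi$ by high $p$-power powers of a lift of a power of the Hasse invariant.

By (H1), $\mathbb T_Q$ is finite over $\Lambda$. By Chebotarev's theorem, the traces of the $\rho_\lambda$ define a map $\mathcal T:G_F\to\mathbb T_Q$. For $v\mid Q$, let $\tilde v$ be the place of $L$ with $\psi_{\tilde v}=\xi_v$. We shall consider approximate derivations $d$ of $\mathbb T_Q$ at $\lambda_0$ which satisfy, on units,
$$d\log\beta_{\mathfrak p_1}\approx\tfrac12\log,\qquad d\log\beta_{\mathfrak p_2}\approx0,\qquad d\log\beta_v\approx\tilde\eta_{\tilde v}\quad(v\mid Q).\tag{4.1}$$

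Call a number *logarithmic* if it has the form $\sum\iota(c_j)\log u_j$ with $c_j\in\overline{\mathbb Q}$ and $u_j\in H^\times$, subject to two conditions. The $u_j$ are units outside the primes which split in neither $K_i$. The $c_j$ and $u_j$ do not depend on $n$, on $Q$, on the stabilization at $Q$, or on $\iota$.

**Proposition 4.2.** *Let $d$ be an approximate derivation at $\lambda_0$ satisfying (4.1).*

(i) *For $g\in G_L$ we have $d\mathcal T(g)\approx\tilde\eta(g)(\psi(g)-\bar\psi(g))$. For $v\mid Q$ we have $d\log\beta_v\approx\tilde\eta_{\tilde v}$ on all of $F_v^\times$.*

(ii) *Let $v\nmid p$ be non-split in $L$, and let $g\notin G_L$ lie in the Weil group at $v$. Then $d\mathcal T(g)$ is $\approx$ a logarithmic number. So is $d\log\beta_{\mathfrak p_i}(p)$, for $i=1,2$.*

*Moreover, every genuine derivation of $\mathbb T_\emptyset$ at $\lambda_0$, with values in $\mathcal O[1/p]$ and vanishing on $\Lambda$, is zero.*

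*Proof.* As in [25], diagonalize a complex conjugation in every $\rho_\lambda$, and write $a_{ij}(g)$ for the matrix entries. Then $a_{11}(g)$, $a_{22}(g)$ and the products $a_{12}(g)a_{21}(h)$ lie in $\frac14\mathbb T_Q$. Fix $g_0\notin G_L$, and put $u_0=a_{12}(g_0)a_{21}(g_0)$. The number $\lambda_0(u_0)$ is a root of unity. The matrices
$$\varrho(g)=\begin{pmatrix}a_{11}(g)&a_{12}(g)a_{21}(g_0)/u_0\\ a_{12}(g_0)a_{21}(g)&a_{22}(g)\end{pmatrix}$$
form a representation over $\mathbb T_Q[1/2u_0]$. It specializes to $\rho_\lambda$ if $\lambda(u_0)\ne0$. At $\lambda_0$ it specializes to $\rho$, in a basis in which $G_L$ is diagonal.

Write $d\varrho=c\rho$. Then $c$ is an approximate cocycle with values in ${\rm ad}^0\rho$, and $d\mathcal T(g)\approx{\rm tr}(c(g)\rho(g))$. Its upper left entry $c^{\rm d}$ is an approximate character of $G_L$, which changes sign under ${\rm Gal}(L/F)$. Its antidiagonal part $c^{\rm a}$ is an approximate homomorphism on $G_H$, equivariant for $G_F$. By class field theory we view them on the ideles of $L$ and of $H$. Both are $\approx0$ on the units outside $pQ$, because the unit groups above $S$ have finite $p$-part.

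*The diagonal part.* For $g\in G_L$ we have $d\mathcal T(g)\approx c^{\rm d}(g)(\psi-\bar\psi)(g)$. For $g\in G_{\tilde v}$ with $v\mid Q$, (H2) also gives $d\mathcal T(g)\approx d\log\beta_v(g)\,(\psi-\bar\psi)(g)$. The elements with $\psi(g)=-\bar\psi(g)$ generate $G_{\tilde v}$. So $c^{\rm d}\approx d\log\beta_v$ on $G_{\tilde v}$.

By (4.1), the difference $c^{\rm d}-\tilde\eta$ is therefore $\approx0$ on all units outside $p$. On $O_{L,p}^\times$ it has the form $b_1\log(z/\bar z)_{\mathfrak p_1}+b_2\log(z/\bar z)_{\mathfrak p_2}$. It kills $\varepsilon_1$ and $\varepsilon_2$, so that
$$(b_1+b_2)\log\varepsilon_1\approx0,\qquad(b_1-b_2)\log\varepsilon_2\approx0 .$$
Hence $b_1\approx b_2\approx0$. As the class number of $L$ is finite, $c^{\rm d}\approx\tilde\eta$. This proves (i).

*The antidiagonal part at $Q$.* Frobenius acts by $-1$ on antidiagonal matrices, and it acts on tame inertia by a power congruent to $1$ modulo $p^n$. So $c^{\rm a}\approx0$ on the units above $Q$.

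*The antidiagonal part at $p$.* Let $\varphi$ be a Frobenius at $\mathfrak p_i$, and put $\beta=\beta_{\mathfrak p_i}$. By (H2),
$$\big(\varrho(h)-\beta(h)\big)\big(\varrho(\varphi)-(\omega/\beta)(\varphi)\big)=0\qquad(h\in G_{\mathfrak p_i}).$$
Take $h\in G_L$, so that $\rho(h)=1$, and apply $d$. We find that $c(h)$ acts by $d\log\beta(h)$ on the fixed line of the antidiagonal involution $w=\xi_{\mathfrak p_i}(\varphi)\rho(\varphi)$. The matrix $w_0={\rm diag}(1,-1)$ anticommutes with $w$. It follows that, for $z\in L_{\mathfrak p_i}^\times$,
$$c^{\rm a}(z)\approx d\log\beta(z\bar z)\cdot w-\tilde\eta(z)\cdot w_0w .\tag{4.2}$$
By (4.1) and equivariance, $c^{\rm a}$ is thus given on the units above $p$ by a combination of $\log z$ and $\log\bar z$. The coefficients are algebraic matrices which depend only on $\psi$ and on the stabilization at $p$.

*Reciprocity.* Let $\mathfrak P$ be a prime of $H$. Let $u$ generate $\mathfrak P^{h_H}$, where $h_H$ is the class number. The form $c^{\rm a}$ is $\approx0$ on the principal idele $u$. So $h_H$ times its value on a uniformizer at $\mathfrak P$ is $\approx$ a fixed algebraic combination of the logarithms of the conjugates of $u$. If $\mathfrak P\mid p$, we take the uniformizer $p$ and use $\log p=0$. Together with (4.2), this proves the assertion about $\beta_{\mathfrak p_i}(p)$.

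If $g\notin G_L$, then $g^2\in G_H$ and $\rho(g)$ is antidiagonal. The cocycle relation gives
$$2\,d\mathcal T(g)\approx{\rm tr}\big(c^{\rm a}(g^2)\rho(g)\big).$$
A place of $F$ which does not split in $L$ lies over a prime which splits in neither $K_i$. This proves (ii).

For a genuine derivation vanishing on $\Lambda$, the same argument applies with equalities and with $\tilde\eta=0$. It gives $c^{\rm d}=0$ and $c^{\rm a}=0$, so $d$ kills $\mathcal T$ and the $\beta_{\mathfrak p_i}$. $\square$

Put $\epsilon=k_0p^n$. Fix a classical weight with $k_1\equiv1+\epsilon$ and $k_2\equiv1$ modulo $k_0p^{2n}$.

**Proposition 4.3.** *Let $Q$ avoid a suitable fixed finite set. For every stabilization, $\lambda_0$ is a point of $\mathbb T_Q$. There is a linear combination $\lambda_1$ of classical points of weight $(k_1,k_2)$ such that $d=(\lambda_1-\lambda_0)/\epsilon$ is an approximate derivation satisfying (4.1).*

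*Proof.* For $Q=\emptyset$ the Hecke operators are semisimple in classical weights, so $\mathbb T_\emptyset$ acts on $\mathbf e_S\mathbb M_\emptyset$. By (H3) and the last assertion of Proposition 4.2, the local factor of $(\mathbb T_\emptyset/\mathfrak a)[1/p]$ at $\lambda_0$ is a field. Hence some polynomial $\mathbf e_0$ in the Hecke operators acts on $(\mathbf e_S\mathbb M_\emptyset/\mathfrak a)[1/p]$ as a non-zero multiple of the projector onto the $\lambda_0$-eigenspace. Let $m_0>0$ be the dimension of this space. We let $Q$ avoid the primes occurring in $\mathbf e_0$.

The spherical vectors of $\mathbf e_0\mathbf e_S\Pi$ generate $m_0$ copies of the irreducible principal series $\pi_Q$. Let $v\mid\ell\in Q$ have uniformizer $\varpi$. In the quotient of the Iwahori–Hecke algebra by the two-sided ideal of the spherical idempotent, the simple reflections act by $-1$. So $\beta_v(\varpi)^2-\omega_v(\varpi)\ell^{-1}$ lies in this ideal. Consequently
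$$\mathbf e=p^C\mathbf e_S\mathbf e_0\prod_{v\mid Q}\big(\beta_v(\varpi)^2-\omega_v(\varpi)\ell^{-1}\big)\big(\beta_v(\varpi)+\xi_v(\varpi)\big)$$
maps $\mathbb M_Q/\mathfrak a$ into a $\lambda_0$-eigenspace, and has rank $m_0$ there. The value of $\lambda_0$ on the factor at $v$ is $2\xi_v(\varpi)^3(1+\ell^{-1})$. So $\lambda_0(\mathbf e)$ has bounded valuation.

For a polynomial $T$ in the Hecke operators, let ${\rm tr}(T)\in A$ be the trace of $\mathbf e^2T$ on $\mathbb M_Q$. It depends only on the image of $T$ in $\mathbb T_Q$, since the classical weights are Zariski dense. We have
$${\rm tr}(T)\equiv m_0\lambda_0(\mathbf e)^2\lambda_0(T)\pmod{\mathfrak a},$$
so $\lambda_0$ is a point of $\mathbb T_Q$. Let $I=\ker\lambda_0$. Since $\mathbf eI\,\mathbb M_Q\subset\mathfrak a\mathbb M_Q$, we have ${\rm tr}(I^2)\subset\mathfrak a^2$.

Let $\kappa:A\to\mathcal O$ be the weight $(k_1,k_2)$ character on $\Lambda$, extended $\Lambda$-linearly by $u\mapsto1+\epsilon\sum_v\tilde\eta_{\tilde v}(u_v)$ on $\Delta_Q$. It is a linear combination of characters of $A$ of this weight. It is multiplicative modulo $p^{2n-C}$, and it maps $\mathfrak a$ into $p^{n-C}\mathcal O$. Put
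$$\lambda_1(T)=\kappa({\rm tr}(T))/\kappa({\rm tr}(1)).$$
This is a linear combination of classical points of weight $(k_1,k_2)$, and the denominator has bounded valuation. So $d$ is bounded, $d(1)=0$ and $d(I^2)\approx0$. Thus $d$ is an approximate derivation. On $A$ we have $\lambda_1\equiv\kappa$ modulo $p^{2n-C}$, which is (4.1). $\square$

## §5. Fourier coefficients

By Lemma 3.1 (ii) and (H2), the products
$$\mathbf a(\nu)=\mathbf W_S(\nu)\prod_{v\mid pQ}\beta_v(\nu)1_{O_v}(\nu)\prod_{v\nmid pSQ}\mathbf W_v(\nu)$$
lie in $p^{-C}\mathbb T_Q$. For a classical point $\lambda$, the series $\sum\lambda(\mathbf a(\nu))q^\nu$ is of the form (3.1). It is invariant under $\Gamma_0(p)\cap\Gamma(N_Q)\subset SL_2(\mathbb Z)$, where $N_Q$ is divisible only by primes of $Q$. Some power of $U_p$ multiplies it by a unit.

Define
$$f=\sum_\psi c_\psi\ \underset{\text{stabilizations}}{\rm average}\ \sum_{\nu\gg0}\lambda_1(\mathbf a(\nu))\,q^\nu.$$
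For $v\mid Q$, let $z_v=(\varpi,\varpi^{-1})\in L^1_v$, and put
$$\phi_Q=\prod_{v\mid Q}\tfrac12(1-z_v)\,\phi_0 .$$
By Lemma 4.1 (i), $z_v\in\gamma\mathsf K$ for some $\gamma\in L^1$ of sign $-1$. Hence
$$\phi_Q\ \text{ is an average of }4^{|Q|}\text{ functions }\ {\rm sgn}(\gamma)\,\gamma\phi_0,\quad\gamma\in L^1.\tag{5.1}$$

**Proposition 5.1.** *The $\nu$-th coefficient of $f$ is $\theta(\nu)+\epsilon\,\Phi_Q(\nu)$, where*
$$\Phi_Q(\nu)\approx\sum_{\nu(x)=\nu}(x\mathcal C_\tau\cdot\mathcal C_\sigma)\,\phi_Q(x)\big(\log x_{++}+\mu_1(x)+\mu_2(x)\big)+\Phi^{\rm alg}(\nu).$$
*The number $\Phi^{\rm alg}(\nu)$ is logarithmic. The $\mu_i$ are bounded, locally constant functions of the $Q$-component of $x$. The function $\mu_1$ is invariant under $\gamma_\sigma$ and $\mu_2$ under $\gamma_\tau$. Up to $\approx$, the sum $\log x_{++}+\mu_1+\mu_2$ is invariant under both.*

*Proof.* At $v\mid pQ$, the average of the two functions $\xi_v1_{O_v}$ is $W_v(\phi_0)$. So $\lambda_0$ contributes $\theta(\nu)$. We compute $d\,\mathbf a(\nu)$ by the Leibniz rule, writing $z=x_{++}$.

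*Split places outside $Q$.* If $v\nmid S$, Proposition 4.2 (i) shows that $d\mathbf W_v(\nu)\approx\int_{\nu(x)=\nu}\phi_0\psi_v\tilde\eta_v$. If $v\mid S$, then $\tilde\eta_v\approx0$ and all traces have derivative $\approx0$. So the same formula applies.

*Places of $Q$.* In the coordinates $z=(z_1,z_2)$ of $L_v=L_{v_1}\times L_{v_2}$, we have
$$(1-z_v)\phi_0=1_{O^\times\times O}-1_{\varpi O\times\varpi^{-1}O^\times}.$$
Since $\psi_{v_1}(\varpi)=-\psi_{v_2}(\varpi)$, the two terms, with their signs, are mapped by $W_v$ to $\psi_{v_2}1_{O}$ and $\psi_{v_1}1_O$. These are the two stabilizations. On the piece belonging to $\psi_{\tilde v}$, put
$$\mu_v(x)=\tilde\eta_{\tilde v}(\nu(x))-\tilde\eta_v(z).$$
Up to $\approx$, this depends only on $z_1$ modulo $\varpi$ on the first piece, and only on $\varpi z_2$ modulo $\varpi$ on the second. By Proposition 4.2 (i), the average of $d\beta_v(\nu)1_O(\nu)$ is $\approx\int\phi_{Q,v}\psi_v(\tilde\eta_v+\mu_v)$.

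*Places above $p$.* Let $o_i={\rm ord}_{\mathfrak p_i}(\nu)$. Then
$$d\log\big(\beta_{\mathfrak p_1}\beta_{\mathfrak p_2}\big)(\nu)\approx\tfrac12\log\nu+o_1\mathcal L_1+o_2\mathcal L_2 ,$$
where $\mathcal L_1,\mathcal L_2$ are logarithmic numbers depending on $\psi$ and on the stabilization at $p$.

*Non-split places $v\nmid p$.* Here $\tilde\eta_v\approx0$. If $\pi_v$ is supercuspidal there is no contribution. Otherwise $d$ acts on the traces at $v$ as $\mathcal L_v\,\partial/\partial X$, at $X=1$, where $\mathcal L_v$ is logarithmic by Proposition 4.2 (ii).

Let $\Phi^{\rm alg}$ be the sum of the terms containing $\mathcal L_1$, $\mathcal L_2$ or an $\mathcal L_v$. The remaining terms add up to
$$\sum_\psi c_\psi\int_{\nu(x)=\nu}\phi_Q(x)\,\psi(z)\Big(\tfrac12\log\nu+\sum_{v\nmid p}\tilde\eta_v(z)+\sum_{v\mid Q}\mu_v(x)\Big)dx .$$
The expression in parentheses is independent of $\psi$ and is $\mathsf K$-invariant up to $\approx$. So (3.2) turns this into a sum over rational $x$. For such $x$,
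$$\sum_{v\nmid p}\tilde\eta_v(z)\approx-\tilde\eta_{\mathfrak p_1}(z)\approx\tfrac12\log(x_{++}/x_{--}).$$
The expression therefore becomes $\log x_{++}+\mu(x)$, where $\mu=\sum\mu_v-\frac12\log\delta$.

It remains to split $\mu$. The coordinates $z_1$ and $\varpi z_2$ give an equivariant, locally constant map $x\mapsto[x]$ from the support of $\phi_Q$ to the group $\prod_{\ell\in Q}L^1(\mathbb F_\ell)$. On each piece, $\mu(x)$ is $\approx-2\eta([x])$ plus a constant. The non-trivial automorphism of $L/K_1$ acts on this group, fixes $\varepsilon_1$ and inverts $\varepsilon_2$. The even part of $\eta$ under it kills $\varepsilon_2$, and the odd part kills $\varepsilon_1$. This gives $\mu\approx\mu_1+\mu_2$. After changing their values within $\approx$, the $\mu_i$ are exactly invariant. $\square$

We define
$$g^{\rm alg}=\sum_{\nu\gg0}P(\nu)\,\Phi^{\rm alg}(\nu)\,q^{{\rm tr}\,\nu}.$$
Call a series *old* if it is a linear combination of series $h(q)$ and $h(q^p)$, where $h$ is a cusp form of weight $k$ and level prime to $p$. On old forms the eigenvalues of $U$ have complex absolute value $p^{1/2}$. So each old form is killed by $R_1(U^2)$ for some $R_1\in\mathbb Q[X]$ with $R_1(1)=1$.

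**Lemma 5.2.** *We have $g^{\rm alg}=\mathcal A+g'$, where $g'$ is old and $U^2\mathcal A=\mathcal A$. The coefficients of $(D_1D_2)^{r/2}\mathcal A$ are logarithmic.*

*Proof.* Let $\mathbf W^p=\mathbf W_S\prod_{v\nmid pS}\mathbf W_v$, and let $W^p$ be its value at $\pi$. Write $\Phi^{\rm alg}=\Phi'+\Phi''$, where $\Phi'$ collects the terms with an $\mathcal L_v$. Both parts vanish unless $o_1,o_2\ge0$.

By Lemma 3.1 (iii), $W^p(\nu)=0$ unless $\chi_v(\delta\nu)=1$ for all $v\nmid p$. Its derivative at a non-split place $v$ vanishes unless $v$ is the only place prime to $p$ with $\chi_v(\delta\nu)=-1$. By the product formula, $\Phi'$ is supported where $o_1+o_2$ is odd, and $\Phi''$ where $o_1+o_2$ is even.

The family $\mathbf W^p$ is fixed by ${\rm diag}(p,p^{-1})$, and $\omega_p(p)=1$. Hence $\mathbf W^p(p^2\nu)=\mathbf W^p(\nu)$, and $\Phi'(p^2\nu)=\Phi'(\nu)$ for $p$-integral $\nu$.

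Let $\Theta^+$ and $\Theta^-$ be the restrictions of $W^p$ to the $p$-integral $\nu$ with $o_1,o_2$ both even, respectively both odd. Then $\Theta^+(\nu)$ and $\Theta^-(p\nu)$ are the coefficients of forms in $\pi$ of level prime to $p$. So the series $\sum P(\nu)\Theta^\pm(\nu)q^{{\rm tr}\,\nu}$ are old.

The function $\Phi''$ is a combination, with logarithmic coefficients, of the functions $o_i\Theta^\pm$. Subtract from $\Phi^{\rm alg}$ the multiples of the $\Theta^-$ which replace $o_i\Theta^-$ by $(o_i-1)\Theta^-$. The result $\Phi_0$ vanishes when $o_1=o_2\le1$. For $p$-integral $\nu$, the difference $\Phi_0(p^2\nu)-\Phi_0(\nu)$ is a combination of the $\Theta^\pm(\nu)$.

If $\nu$ is $p$-integral and $p^2\mid{\rm tr}\,\nu$, then either $p^2\mid\nu$ or $o_1=o_2\le1$. Since $P$ is homogeneous of degree $r$, it follows that $(U^2-1)g^{\rm alg}$ is old. Choose $R_1$ as above such that $R_1(U^2)$ kills this old form, and put $\mathcal A=R_1(U^2)g^{\rm alg}$. Then $U^2\mathcal A=\mathcal A$. The difference $g^{\rm alg}-\mathcal A$ is old, because $1-R_1(X)$ is divisible by $X-1$. $\square$

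## §6. A uniform bound for overconvergence

**Proposition 6.1.** *Let $f$ be a Hilbert cusp form of weight $(k_1,k_2)$, with $k_i\equiv1\bmod k_0$, of level $\Gamma_0(p)$ at $p$ and with $p$-integral coefficients. Suppose that $f$ lies in a finite-dimensional $U_p$-stable space on which $U_p$ has unit eigenvalues. Suppose that $[f]$ has level $\Gamma_0(p)\cap\Gamma(N')$, with $N'\ge3$ prime to $p$. Put*
$$f^\natural=[f]/E^{(k_1+k_2-2)/k_0}.$$
*Then, for all $j\ge1$, the series $E^{Cj}f^\natural$ is congruent modulo $p^j$ to a modular form on $\Gamma(N')$ of weight $k+Cjk_0$. The constant $C$ depends only on $p$ and $r$.*

*Proof.* Let $Y$ be the connected Hilbert moduli scheme over $\overline{\mathbb Z}_p$, of full level prime to $p$, on whose $\Gamma_0(p)$-cover $f$ lives. A modular curve maps to $Y$, inducing the diagonal.

Since $p$ splits in $F$, the $p$-divisible group over $Y$ is a product of two groups of dimension $1$ and height $2$. Their Hasse invariants $h_1,h_2$ vanish on smooth transversal divisors [11]. Both restrict to the Hasse invariant of the modular curve. For an integral point $y$, let $d_i(y)\in[0,1]$ be the truncated valuation of $h_i$.

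For $0\le b\le1/8$, let $Y(b)$ be the locus where $d_1,d_2\le b$. The canonical subgroups make $f$ a section over $Y(b)$. With $|p|=1/p$, put
$$\|f\|_b=\sup_{y\in Y(b)}|f(y)|\ p^{(k_1d_1(y)+k_2d_2(y))/(p-1)} .$$
The special fibre of $Y$ is irreducible [21]. So $\|f\|_0$ is the supremum of the absolute values of the Fourier coefficients.

The operator $U_p$ is $p^{-2}$ times a sum over quotients by subgroups complementary to the canonical subgroup. Such a quotient divides $d_i$ by $p$, and acts on the $i$-th Hodge line with valuation $d_i/p$ ([17], §3.10). Since $\frac1p+\frac1{p(p-1)}=\frac1{p-1}$, we get
$$\|U_pf\|_b\le p^2\|f\|_{b/p}.\tag{6.1}$$

Next we claim that
$$\|f\|_{b/p}\le\|f\|_0^{1-1/p}\,\|f\|_b^{1/p}.\tag{6.2}$$
Let $y\in Y(b/p)$ be non-ordinary. On its residue polydisc choose coordinates $u_1,u_2$, with $u_i$ lifting $h_i$ whenever $d_i(y)>0$. For $0<s\le p$, consider the points where these $u_i$ have valuation $s\,d_i(y)$, and where the other coordinate, if there is one, is that of $y$. The logarithm of the weighted supremum of $f$ over these points is a convex function of $s$, as one sees from the Laurent expansion. It is at most $\log\|f\|_{sb/p}$. Also $\|f\|_{b'}\to\|f\|_0$ as $b'\to0$, since the $Y(b')$ are a fundamental system of neighbourhoods of $Y(0)$. Comparing $s=1$ with $s\to0$ and $s=p$ gives (6.2).

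On the given finite-dimensional space, $U_p$ does not increase $\|\cdot\|_0$ and has unit eigenvalues. So it is a bijective isometry for this norm. Let $M$ be the supremum of $\|\cdot\|_{1/8}/\|\cdot\|_0$ on the space. By (6.1) and (6.2) we have $M\le p^2M^{1/p}$. Hence
$$\|f\|_{1/8}\le p^4 .$$

The bracket is obtained by applying the two partial Gauss–Manin operators, $r$ times in all, and restricting to the diagonal. In the combination given by $B_{k_1,k_2}$, the terms outside the Hodge line cancel (cf. [19]). The operators are integral, and so are the coefficients of $B_{k_1,k_2}$. On a product of annuli $|u_1|=|u_2|=p^{-d}$, each derivative increases the supremum by a factor of at most $p^d$. On the modular curve we have $|E|=p^{-4d}$ for $d\le1/8$, since $E$ lifts the fourth power of the Hasse invariant. It follows that $|f^\natural|\le p^{r+4}$ on the locus $d\le1/8$ of $X(N')$.

Let $u$ be a parameter on a supersingular disc, lifting the Hasse invariant. The coefficient of $u^{-i}$ in $f^\natural$ has absolute value at most $p^{r+4-i/8}$. So modulo $p^j$, the section $f^\natural$ has poles of order at most $8(j+r+4)$. Modulo $p^j$, the power $E^i$ is divisible by $u^{4(i-j)}$. Hence $E^{Cj}f^\natural$ is a modular form modulo $p^j$. It lifts to characteristic zero by [17], §1.7. $\square$

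## §7. Overconvergence and algebraicity

We use the following consequence of the irreducibility of the Igusa tower ([17], §4.4). If a constant is congruent modulo $p^j$ to an integral $p$-adic modular form of weight $k$, of any tame level, then it is divisible by $p^{j-C}$. In particular, a form of weight $k$ and level prime to $p$ with bounded non-constant coefficients has a bounded constant term.

*Proof of Theorem B.* Put
$$h=g^{\rm an}+g^{\rm alg}-k_0^{-1}\log(E)\,g_0 .$$
Fix $N_0\ge3$ prime to $p$, and let $Q$ avoid $N_0$. Call a bounded series *$n$-classical of level $N$* if its product with $E^{Cn}$ is $\approx$ a modular form of weight $k+Cnk_0$ on $\Gamma(N)$.

Let $f$ be the form of section 5. By Proposition 6.1 with $j=2n$, the series $(f^\natural-g_0)/\epsilon$ is $n$-classical of level $N_0N_Q$. Modulo $p^{2n-C}$ we have
$$B_{k_1,k_2}\equiv P+\epsilon P^\flat,\qquad E^{-(k_1+k_2-2)/k_0}\equiv1-p^n\log E .$$
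Proposition 5.1 therefore gives
$$(f^\natural-g_0)/\epsilon\approx\Sigma\big(\phi_QP\,(\log x_{++}+\mu_1+\mu_2)\big)+\Sigma(\phi_0P^\flat)+g^{\rm alg}-k_0^{-1}\log(E)\,g_0 .\tag{7.1}$$

Each function $l_i+\mu_i$ is invariant under one of $\gamma_\tau,\gamma_\sigma$, and their sum is invariant under both up to $\approx$. So each is invariant under both up to $\approx$. The first term on the right of (7.1) is thus
$$\approx\ \sum_{i=1,2}\big(\Sigma_i(\phi_QPl_i)+\Sigma_i(\phi_QP\mu_i)\big).$$
By Lemma 2.1, $\Sigma_i(\phi_QP\mu_i)$ is the non-constant part of a modular form of weight $k$ and level $N_Q$, after enlarging the exponents in $N_Q$. By (5.1) and Lemma 2.2, the same holds for $\Sigma_i(\phi_QPl_i)-\Sigma_i(\phi_0Pl_i)$. All these series are bounded. Comparing with (2.2), we conclude that $c_Q+h$ is $n$-classical of level $N_0N_Q$ for some bounded constant $c_Q$.

Repeat the construction with a set $Q'$ disjoint from $Q$. The constant $c_Q-c_{Q'}$ is $n$-classical, hence $\approx0$. We obtain two modular forms of the same weight, of levels $N_0N_Q$ and $N_0N_{Q'}$, whose $q$-expansions are $\approx$ each other. Multiply them by $p^C$ and reduce modulo $p^{n-C}$. By the $q$-expansion principle, they then define the same section on $X(N_0N_QN_{Q'})$. This section is invariant under $SL_2(\mathbb Z/N_Q)\times SL_2(\mathbb Z/N_{Q'})$. So it descends to $X(N_0)$, and it lifts to characteristic zero. Hence $c_Q+h$ is $n$-classical of level $N_0$.

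For the same reason as before, the constants belonging to $n$ and $n+1$ are $\approx$ each other. So they converge to some $c_0$. There are therefore modular forms $h_n$ of level $N_0$ with
$$c_0+h\equiv h_nE^{-Cn}\pmod{p^{n-C}} .$$
The difference of two consecutive approximations is $p^{n-C}E^{-C(n+1)}$ times an integral modular form. So they converge wherever $|E|^C>|p|$, and $c_0+h$ is overconvergent of tame level $N_0$. Taking two coprime values of $N_0$ shows that it has tame level one. $\square$

*Proof of Theorem A.* Write $g^{\rm alg}=\mathcal A+g'$ as in Lemma 5.2. Choose $R_1\in\mathbb Q[X]$ with $R_1(1)=1$ such that $R_1(U^2)$ kills $g'$ and $g_0$.

For an overconvergent form $g$, the series
$$U(\log(E)\,g)-\log(E)\,Ug=U\big(\log(E(q)/E(q^p))\,g\big)$$
is overconvergent, because $E(q)/E(q^p)$ is an overconvergent function congruent to $1$ modulo $p$. Hence $R_1(U^2)(\log(E)g_0)$ is overconvergent. By Theorem B, so is
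$$h'=R_1(U^2)(c_0+g^{\rm an})+\mathcal A .$$

The operator $U$ is compact. Write $h'=h'_1+h'_2$, with $h'_1$ in the generalized eigenspace where $U^2=1$ and $h'_2$ in its complement. There is a polynomial $R_2$ with $R_2(1)=1$ such that $U^{2n}R_2(U^2)h'_2\to0$.

The form $h'_1$ has slope $r<k-1$. By Coleman's theorem [5], overconvergent generalized eigenforms of such slope are classical, so $h_1'\in M_k(\Gamma_0(p))$. On Eisenstein series and on old cusp forms, $U^2$ does not have the eigenvalue $1$. Thus $h'_1$ is new, and $(U^jh'_1)[t]=0$ for all $j$. It follows that
$$\lim_{n\to\infty}\big(R_0(U^2)R_2(U^2)\,U^{2n+e}h'\big)[t]=0 .$$
By Proposition 2.3, and since $U^2\mathcal A=\mathcal A$, this says that
$$2G=-\sum_mt_m\,\mathcal A[mp^e].$$

By Lemma 5.2, the number $(D_1D_2)^{r/2}G$ is therefore logarithmic. That is, it equals $\sum\iota(c_j)\log u_j$, where the $c_j$ and $u_j$ are independent of $\iota$. The number $G$ does not depend on $\iota$ either. Averaging over the embeddings of a number field containing the $c_j$ replaces them by rational numbers $c_j'$. The element $\alpha=\prod u_j^{c'_j}\in H^\times\otimes\mathbb Q$ has the required properties. $\square$
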